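\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Mass}{\mathbf M}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\LI}[1]{(\mathrm{L}_{#1})}
\newcommand{\WI}[1]{(\mathrm{W}_{#1})}

\begin{document}

\title[Invariant Measures on Area-Minimizing Cycles]{\bf Invariant Measures on Area-Minimizing Cycles in Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

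\keywords{Foliated Plateau problem, Area-minimizing cycles, Transverse measures, Waist inequalities, Factors of i.i.d.\\
\indent 2020 {\it Mathematics Subject Classification:} 49Q15, 53C23, 53C42, 37A20, 20F67.}

\begin{abstract}
We solve the existence problem for transverse measures in the foliated Plateau problem, with coefficients modulo two, on every closed $n$-manifold of negative curvature. For each $1\le k\le n-1$, the complete area-minimizing $k$-cycles of the universal cover carry a nonzero measure which is invariant under the fundamental group and has finite area per fundamental domain. For $k\ge2$ it can be taken to be a probability measure. Existence holds more generally on every closed aspherical manifold with exact fundamental group and, for hypersurfaces, on every closed manifold with infinite fundamental group.
\end{abstract}

\maketitle

{\setcounter{tocdepth}{2}\tableofcontents}

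\section{Introduction and Preliminaries}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, with universal cover $X$ and infinite fundamental group $\Gamma$. A {\it minimizing $k$-measure} on $M$ is a nonzero $\Gamma$-invariant measure on the space of nonzero complete area-minimizing $k$-cycles modulo two in $X$, for which the integral of the area in a fundamental domain is finite. The simplest examples are Lebesgue measure on a family of parallel $k$-planes when $M$ is a flat torus, and counting measure on the lifts of a closed geodesic when $M$ is negatively curved. More generally, in negative curvature every invariant measure of the geodesic flow gives a minimizing $1$-measure.

\medskip

In his work on the foliated Plateau problem \cite{Gr1,Gr2}, Gromov proposed to treat the complete $k$-dimensional minimal varieties of $M$ as the leaves of a single foliated space, which replaces the geodesic flow (see \cite{Alv} for a recent survey). A minimizing $k$-measure is a transverse invariant measure on such a space. In negative curvature, individual leaves can be obtained from the asymptotic Plateau problem (\cite{An}, \cite{Gr1}, \cite{BL}). For $k=1$ one gets an invariant measure by averaging along any leaf. For $k\ge2$ this is no longer possible, because the leaves satisfy a linear isoperimetric inequality and the boundary terms do not go away. Measures on these spaces, or on closely related spaces of minimal surfaces, have therefore been built from additional structure. This can be a real homology class of codimension one \cite{AB}, a totally geodesic foliation and its deformations (\cite{Gr1}, \cite{Lo}), or a supply of surface subgroups (\cite{KM}, \cite{CMN}, \cite{Lab}).

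As far as we know, it has been open whether a general closed manifold of negative curvature carries any such measure for $2\le k\le n-1$. We prove that it always does, and that the measure can be taken to be a probability (Theorem \ref{thm:hyp}). We obtain minimizing measures in all dimensions on every closed aspherical manifold whose fundamental group is exact, for instance hyperbolic, linear or amenable (Theorem \ref{thm:main}). In codimension one no hypothesis is needed beyond $\Gamma$ being infinite (Theorem \ref{thm:codim1}). The metric is arbitrary in all three results. In the aspherical case the construction uses no homology classes, subgroups or finite covers of $M$. The coefficients are $\Z_2$ throughout.

The rest of this section collects the background. In the second section we first treat the case in which the linear isoperimetric inequality for $(k-1)$-cycles fails. There we average over large solutions of the Plateau problem, in the manner of Plante \cite{Pl}. The main work is in the opposite case. We sweep out $X$ by random cycles built from independent labels, and decrease their area by local replacements. If there were no minimizing probability measure, the whole sweepout would become arbitrarily sparse. We exclude this by a waist inequality for random cycles. Its proof combines the filling argument of Almgren \cite{Alm} and Gromov \cite{Gr3} with a version of Fr\k{a}czyk's theorem that sparse factors of i.i.d.\ can be cut cheaply into finite pieces \cite{Fr}. For waist inequalities in families of finite covers and locally symmetric spaces, see \cite{BS}, \cite{FL}. We end with two examples.

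\subsection{Area-minimizing cycles}

We use the theory of flat chains modulo two (\cite{Fl}, \cite[4.2.26]{Fe}, \cite{Wh1}, \cite{Wh2}). A {\it $j$-chain} $T$ is a countably $j$-rectifiable Borel subset of $X$ of locally finite $\mathcal H^j$ measure, taken up to null sets. Addition is symmetric difference. We write $\|T\|$ for the restriction of $\mathcal H^j$ to $T$, and $\Mass(T)=\|T\|(X)$. The chain is {\it normal} if its flat boundary $\partial T$ is a $(j-1)$-chain in this sense. We say that $T_i\to T$ if in every ball we can write $T_i+T=U_i+\partial V_i$ with $\Mass(U_i)+\Mass(V_i)\to0$. This local flat topology is separable and metrizable. We need the following standard facts.

\begin{itemize}
\item[(F1)] ({\it Compactness.}) A sequence of normal chains whose masses and boundary masses are locally bounded has a subsequence converging to a normal chain. The mass in an open set is lower semicontinuous.

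\item[(F2)] ({\it Slicing.}) Let $T$ be a normal $j$-chain and $G$ a locally Lipschitz map to $\R^i$, $i<j$. For almost every $y$, the slice $T\cap\{G=y\}$ is a normal $(j-i)$-chain with boundary $\partial T\cap\{G=y\}$. If $g$ is a locally Lipschitz function, then for almost every $r$
$$\partial(T\cap\{g\le r\})=\partial T\cap\{g\le r\}+T\cap\{g=r\},$$
and $\int\Mass(T\cap\{g=r\})\,dr\le{\rm Lip}(g)\,\Mass(T)$.

\item[(F3)] ({\it Deformation.}) Let $T$ be a compactly supported normal $j$-chain in $\R^n$ and $s>0$. Then $T=Z+Q+\partial S$, where $Z$ is a sum of distinct $j$-faces of a cubical grid of side $s$, $\Mass(Q)\le Cs\,\Mass(\partial T)$, and $S$ is normal. All three chains lie within distance $Cs$ of $\spt T$, and $C=C(n)$.
\end{itemize}

Fix $o\in X$, and let $B_R$ be the open ball of radius $R$ about $o$. The {\it deficit} of a $k$-chain $T$ is
$$\Delta_R(T):=\sup_S\big\{\|T\|(B_R)-\|T+\partial S\|(B_R)\big\},$$
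where $S$ runs over the normal $(k+1)$-chains with compact support in $B_R$. It is nondecreasing in $R$ and depends only on $T\cap B_R$.

A cycle $T$ is {\it area-minimizing} if $\Delta_R(T)=0$ for all $R$. When $X$ is contractible, this means that $T$ has least area among all cycles which agree with it outside a compact set. The support of an area-minimizing cycle is a smooth minimal submanifold outside a closed set of dimension at most $k-2$, and at most $k-7$ if $k=n-1$ \cite{Fe2}. Since $M$ is compact, the monotonicity formula gives the following.

\begin{itemize}
\item[(F4)] ({\it Density.}) There is $c_0>0$ such that $\|T\|(B(x,1))\ge c_0$ whenever $x\in\spt T$ and $T$ is area-minimizing and has no boundary in $B(x,1)$.
\end{itemize}

Fix a bounded Borel fundamental domain $\Omega\subset X$. The {\it intensity} of a $\Gamma$-invariant measure $\nu$ on $k$-chains is
$$I(\nu):=\int\|T\|(\Omega)\,d\nu(T).$$
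For a random chain $T$ with invariant law we write $I(T)$. Covering $B_R$ by $C_R$ translates of $\Omega$, we get
\begin{equation}\label{eq:balls}
\int\|T\|(B_R)\,d\nu(T)\le C_R\,I(\nu).
\end{equation}

\begin{definition}
A {\it minimizing $k$-measure} on $M$ is a $\Gamma$-invariant Borel measure $\nu$ on the set of nonzero area-minimizing $k$-cycles of $X$ such that $0<I(\nu)<\infty$.
\end{definition}

By (F4) and \eqref{eq:balls}, the cycles which meet a given ball have finite $\nu$-measure. The product $d\nu(T)\,d\|T\|(x)$ descends to a finite measure on the space $\{(T,x):x\in\spt T\}/\Gamma$, and $\nu$ is its transverse part.

\subsection{Isoperimetric inequalities and exact groups}

Fix a smooth triangulation of $M$ and lift it to $X$. Then $\Gamma$ acts freely on the simplices. Choose one simplex $\sigma_0$ in each orbit and put $x(\gamma\sigma_0):=\gamma$. Let $N$ be an upper bound both for the number of orbits and for the number of simplices which meet a given one. A {\it simplicial $j$-chain} is any set of $j$-simplices, possibly infinite, and $|c|$ denotes its cardinality. The sum of all $n$-simplices is denoted by $[X]$. It is the only nonzero simplicial $n$-cycle.

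\begin{definition}
We say that $X$ satisfies the {\it linear isoperimetric inequality} $\LI{j}$ if there is $C$ with the following property. Whenever $z$ is the boundary of a finite simplicial $(j+1)$-chain, it is the boundary of one with at most $C|z|$ simplices.
\end{definition}

If $\Gamma$ is word hyperbolic, then $\LI1$ holds. Indeed, a finite $1$-cycle is an edge-disjoint union of loops, and the Dehn function is linear. If $\Gamma$ is amenable, then $\LI{n-1}$ fails, as one sees from F\o lner sets, since a finite $n$-chain is determined by its boundary.

\begin{definition}
The group $\Gamma$ is {\it exact}, or has {\it property A}, if for every finite $F\subset\Gamma$ and $\varepsilon>0$ there are a finite set $F'\subset\Gamma$ and probability vectors $m_x\in\ell^1(\Gamma)$, supported in $xF'$, such that
$$\|m_x-m_y\|_1\le\varepsilon\quad\hbox{whenever } x^{-1}y\in F.$$
\end{definition}

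This formulation is taken from \cite{HR}. Amenable groups, groups of finite asymptotic dimension \cite{HR} and linear groups \cite{GHW} are exact. Word hyperbolic groups have finite asymptotic dimension \cite{Ro}, so they are exact.

\subsection{Factors of i.i.d.}

Give each $\gamma\in\Gamma$ an independent label from a standard atomless probability space. A random object is a {\it factor of i.i.d.}, or simply a {\it factor}, if it is a measurable $\Gamma$-equivariant function of the labels. We enlarge the label space whenever fresh independent labels are needed. Doing so countably many times gives again a standard probability space. Independent labels on the simplices are obtained by assigning $\sigma$ to $x(\sigma)$.

Since $\Gamma$ is infinite, invariant events have probability $0$ or $1$. If $\Gamma$ is nonamenable, with finite generating set $F$, the shift action also has a spectral gap \cite{LR}. This means that there is $\kappa_0>0$ such that every square-integrable real factor $(f_\gamma)_{\gamma\in\Gamma}$ satisfies the Poincar\'e inequality
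\begin{equation}\label{eq:gap}
\kappa_0\,{\rm Var}(f_e)\le\sum_{s\in F}\E|f_s-f_e|^2,
\end{equation}
where $e$ is the identity of $\Gamma$.

Let $\mathcal C_j$ be the group of simplicial $j$-chains which are factors. The {\it density} of $c\in\mathcal C_j$ is
$$\rho(c):=\sum_{x(\sigma)=e}\Prob(\sigma\in c).$$
Then $\rho(c+c')$ is a metric on $\mathcal C_j$, and $\rho(\partial c)\le(n+1)\rho(c)$.

We will use the {\it mass transport identity} $\sum_yf(e,y)=\sum_xf(x,e)$, valid for any $f\ge0$ on $\Gamma\times\Gamma$ which is invariant under the diagonal action. It has the following consequence. If $(c_\gamma)_{\gamma\in\Gamma}$ is a factor family of finite chains with $\E|c_e|<\infty$, then almost surely each simplex lies in finitely many $c_\gamma$, and
\begin{equation}\label{eq:mtp}
\rho\Big(\sum_\gamma c_\gamma\Big)\le\E|c_e|.
\end{equation}

Finally, we recall the coupling by exponential clocks (see \cite{BNS}). Let $(\zeta_\gamma)$ be independent exponential variables of mean one. For a probability vector $p$ on $\Gamma$, let $a_p$ be the element which minimizes $\zeta_\gamma/p(\gamma)$. If $p(\gamma)p'(\gamma)>0$, then
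$$\Prob(a_p=a_{p'}=\gamma)=\Big(\sum_{\beta}\max\Big\{\frac{p(\beta)}{p(\gamma)},\frac{p'(\beta)}{p'(\gamma)}\Big\}\Big)^{-1}\ge\frac{\min\{p(\gamma),p'(\gamma)\}}{\sum_\beta\max\{p(\beta),p'(\beta)\}}.$$
Summing over $\gamma$, we obtain
\begin{equation}\label{eq:clocks}
\Prob(a_p\ne a_{p'})\le\|p-p'\|_1.
\end{equation}

\section{Minimizing Measures on Closed Manifolds}

Our results are the following three theorems.

\begin{theorem}\label{thm:main}
Let $M$ be a closed aspherical Riemannian $n$-manifold with exact fundamental group. Then $M$ carries a minimizing $k$-measure for every $1\le k\le n-1$.
\end{theorem}

\begin{theorem}\label{thm:hyp}
Let $M$ be a closed aspherical Riemannian $n$-manifold with word hyperbolic fundamental group, for instance a closed manifold of negative curvature. Then for every $2\le k\le n-1$ it carries a minimizing $k$-measure which is a probability measure.
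\end{theorem}

\begin{theorem}\label{thm:codim1}
Every closed Riemannian manifold of dimension $n\ge2$ with infinite fundamental group carries a minimizing $(n-1)$-measure. It carries one which is a probability measure if and only if the fundamental group is nonamenable.
\end{theorem}

The proofs are given in Subsection \ref{sec:descent}. Until then we fix $1\le k\le n-1$, and $M$ is assumed to be aspherical only where this is stated.

\subsection{Almost minimizing measures}

Let $\mathcal N$ be the space of $k$-chains whose boundary is a simplicial chain. Boundary masses are locally bounded on $\mathcal N$. Hence, by (F1), for any sequence of numbers $L_R$ the set
\begin{equation}\label{eq:compact}
\mathcal K=\{T\in\mathcal N:\|T\|(B_R)\le L_R\hbox{ for all }R\in\N\}
\end{equation}
is compact. We begin with the usual closure property of minimizers, allowing a small error.

\begin{lemma}\label{lem:closure}
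Let $T_i\to T$ in $\mathcal N$, with locally bounded masses. Suppose that for each $R$ we have $\Delta_R(T_i)\to0$, and that $\spt\partial T_i$ misses $B_R$ for large $i$. Then $T$ is an area-minimizing cycle and $\|T_i\|\to\|T\|$ as Radon measures.
\end{lemma}

\begin{proof}
Clearly $\partial T=0$. Fix $R$ and write $T_i+T=U_i+\partial V_i$ in $B_{R+1}$, with $\Mass(U_i)+\Mass(V_i)\to0$. By (F2), after passing to a subsequence there is $r\in(R,R+1)$ such that $S_i=V_i\cap B_r$ satisfies
$$\partial S_i=(T_i+T)\cap B_r+E_i,\qquad\Mass(E_i)\to0.$$
Let $S$ be a normal $(k+1)$-chain with compact support in $B_R$. Comparing $T_i$ with $T_i+\partial(S_i+S)$, we get
$$\|T_i\|(B_r)\le\|T+\partial S\|(B_r)+\Mass(E_i)+\Delta_{R+1}(T_i).$$
By lower semicontinuity, $T$ is area-minimizing. Taking $S=0$ gives $\|T_i\|(B_r)\to\|T\|(B_r)$. Together with lower semicontinuity on open sets, this gives convergence of the measures in $B_r$. The argument applies to every subsequence and every $R$.
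\end{proof}

The next estimate prevents the area from concentrating on a set of chains of small measure. It relies on the finiteness of the coefficient group.

\begin{lemma}\label{lem:ui}
There are $R_0$ and $C$, with $\overline\Omega\subset B_{R_0}$, such that for every $\varepsilon>0$ there is $L$ for which
$$\|T\|(\Omega)\le L+\varepsilon\|T\|(B_{R_0})+C\Delta_{R_0}(T)\quad\hbox{for all }T\in\mathcal N.$$
\end{lemma}

\begin{proof}
Cover $\overline\Omega$ by finitely many coordinate balls $U$ such that the concentric balls $3U$ are relatively compact in their charts. Let $B_{R_0}$ contain all the $3U$. By (F2), there is a ball $U'$ between $U$ and $2U$ such that $T'=T\cap U'$ satisfies
$$\Mass(\partial T')\le C\big(1+\|T\|(B_{R_0})\big).$$
For small $s$, apply (F3) in the chart to write $T'=Z+Q+\partial S$ inside $3U$. The mass of $Z$ is at most the area $L(s)$ of the $k$-skeleton of the grid in $3U$. Since $T+\partial S=(T\setminus U')+Z+Q$, we have
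$$\|T\|(U)\le\Delta_{R_0}(T)+L(s)+Cs\big(1+\|T\|(B_{R_0})\big).$$
Now sum over the balls $U$ and choose $s$ small.
\end{proof}

In the following statement the integrals of $\Delta_R$ may be read as upper integrals. In our applications $\Delta_R$ is a simple function.

\begin{proposition}\label{prop:limit}
Let $\nu_i$ be $\Gamma$-invariant measures on $\mathcal N$ such that:
\begin{itemize}
\item[(a)] $\theta\le I(\nu_i)\le\Lambda$ for some constants $0<\theta\le\Lambda<\infty$;
\item[(b)] for every $R$, we have $\int\Delta_R\,d\nu_i\to0$ and $\nu_i\{\spt\partial T\cap B_R\ne\emptyset\}\to0$;
\item[(c)] $\limsup_i\nu_i\{\|T\|(\Omega)>0\}<\infty$.
\end{itemize}
Then $M$ carries a minimizing $k$-measure. If the $\nu_i$ are probability measures, it carries one which is a probability measure.
\end{proposition}

\begin{proof}
Let $Y$ be the product of $\mathcal N$ and the space of Radon measures on $X$. We regard $\nu_i$ as a measure on $Y$ through the map $T\mapsto(T,\|T\|)$. For $R\in\N$ choose a continuous function $\chi_R$ with $1_{B_R}\le\chi_R\le1_{B_{R+1}}$, and put
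$$w(T,\mu):=\sum_{R\ge1}\frac{2^{-R}}{1+C_{R+1}}\min\{1,\mu(\chi_R)\}.$$
The function $w$ is continuous, bounded by $1$, and positive exactly where $\mu\ne0$. By \eqref{eq:balls}, the measures $w\nu_i$ have total mass at most $\Lambda$. By \eqref{eq:balls} and Markov's inequality, we can make $\nu_i(\mathcal N\setminus\mathcal K)$ uniformly small by taking the $L_R$ in \eqref{eq:compact} large. So the $w\nu_i$ are tight, and a subsequence converges weakly to a finite measure $\lambda$.

Let $Y_0$ be the set of pairs $(T,\|T\|)$ with $T$ an area-minimizing cycle. It is closed by Lemma \ref{lem:closure}. Fix $\mathcal K$ and a neighbourhood $\mathcal U$ of $Y_0$. By the same lemma and compactness, there is $R$ such that $(T,\|T\|)\in\mathcal U$ whenever $T\in\mathcal K$, $\Delta_R(T)\le1/R$ and $\spt\partial T$ misses $B_R$. Hence (b) and tightness give $(w\nu_i)(Y\setminus\mathcal U)\to0$. It follows that $\lambda$ is carried by $Y_0$.

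Set $\nu:=w^{-1}\lambda$ on $\{w>0\}$. Let $\mathcal F$ be the class of bounded continuous functions on $Y$ which vanish on $\{\mu(\chi)\le\eta\}$ for some $\eta>0$ and some nonnegative $\chi\in C_c(X)$. For $f\in\mathcal F$, the function $f/w$, extended by zero, is bounded and continuous. Therefore
\begin{equation}\label{eq:conv}
\int f\,d\nu_i\to\int f\,d\nu\quad\hbox{for all }f\in\mathcal F.
\end{equation}
The class $\mathcal F$ is $\Gamma$-invariant and determines $\nu$, so $\nu$ is invariant. Applying \eqref{eq:conv} to truncations of $\mu(\chi_R)$ shows that $I(\nu)<\infty$. If the $\nu_i$ are probability measures, \eqref{eq:conv} also shows that $\nu$ has total mass at most one.

It remains to prove that $\nu\ne0$. Apply Lemma \ref{lem:ui} with $\varepsilon C_{R_0}\Lambda=\theta/4$. By (a) and (b), for large $i$
$$\int\min\{\|T\|(\Omega),L\}\,d\nu_i\ge\theta/2.$$
Fix an integer $R\ge R_0$ and put $f=(\min\{\mu(\chi_R),L\}-\eta)_+\in\mathcal F$. By (c), if $\eta$ is small then $\int f\,d\nu_i\ge\theta/4$ for large $i$. So $\nu\ne0$ by \eqref{eq:conv}. When $\nu$ is finite, we normalize it.
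\end{proof}

\begin{remark}\label{rem:c}
Suppose that, for large $i$, we have $\Delta_{R_0+1}=0$ almost everywhere with respect to $\nu_i$. Then (c) follows from (a) and (b). Indeed, by (F4), a chain with $\|T\|(\Omega)>0$ and no boundary in $B_{R_0+1}$ has mass at least $c_0$ in that ball, and we apply \eqref{eq:balls}.
\end{remark}

To pass from rectifiable chains to simplicial ones, we count intersections with a random dual cell decomposition. This gives a linear and equivariant substitute for the Federer--Fleming deformation.

\begin{lemma}\label{lem:P}
Using fresh labels, one can assign equivariantly to each $j$-chain $T$ a random simplicial $j$-chain $PT$, with the following properties.
\begin{itemize}
\item[(i)] The coefficient of $\sigma$ in $PT$ depends only on the labels and on the part of $T$ in the open star ${\rm st}(\sigma)$. Moreover, $\Prob(\sigma\in PT)\le C\|T\|({\rm st}(\sigma))$.
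\item[(ii)] For any given chains, almost surely $P(T+T')=PT+PT'$, $PT=T$ if $T$ is simplicial, and $\partial PT=P\partial T$ if $T$ is normal.
\end{itemize}
In particular, there is $C_0$ such that $\E|PT|\le C_0\Mass(T)$ for every $T$, and $\rho(PT)\le C_0I(T)$ for every factor chain $T$ which is independent of the fresh labels.
\end{lemma}

\begin{proof}
Give the vertices $v$ independent labels $b_v$, uniform in $[0,1]$. Let $\lambda_v$ be the barycentric coordinates, and put $f_v=\exp(b_v)\lambda_v$. The dual cell of $\sigma=[v_0,\dots,v_j]$ is
$$\sigma^*:=\{f_{v_0}=\dots=f_{v_j}=\max_vf_v\}.$$
On $\sigma^*$ we have $\lambda_{v_i}\ge1/(3n+3)$ for all $i$. These inequalities define a compact subset of ${\rm st}(\sigma)$ on which the map
$$G_\sigma:=\big(\log(\lambda_{v_i}/\lambda_{v_0})\big)_{i=1}^j$$
is Lipschitz. Moreover, $\sigma^*\subset\{G_\sigma=y_\sigma\}$, where the random vector $y_\sigma=(b_{v_0}-b_{v_i})_{i=1}^j$ has a bounded density. By the area formula,
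$$\E\,\#(T\cap\sigma^*)\le C\|T\|({\rm st}(\sigma)).$$
For the same reason, a $j$-chain almost surely misses the dual cells of the $(j+1)$-simplices. Let $PT$ consist of the $j$-simplices $\sigma$ for which $\#(T\cap\sigma^*)$ is odd. This gives (i) and additivity. A $j$-simplex meets its own dual cell in one point and meets the dual cell of no other $j$-simplex. So $P$ fixes simplicial chains.

Let $T$ be normal, and let $\tau$ be a $(j-1)$-simplex with first vertex $v_0$. The function $g=\max_{v\notin\tau}f_v/f_{v_0}$ is locally Lipschitz on ${\rm st}(\tau)$, and
$$\tau^*=\{G_\tau=y_\tau,\ g\le1\},\qquad\bigcup_{\sigma\supset\tau}\sigma^*=\{G_\tau=y_\tau,\ g=1\},$$
where the union is over $j$-simplices. Almost surely (F2) applies to $T$ and $G_\tau$ at the value $y_\tau$. Adding the same constant to all $b_v$ with $v\in\tau$ leaves $y_\tau$ unchanged and rescales $g$. So, by Fubini's theorem, almost surely (F2) also applies to the resulting $1$-chain and $g$ at the value $1$. Thus
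$$\partial(T\cap\tau^*)=\partial T\cap\tau^*+\sum_{\sigma\supset\tau}T\cap\sigma^*.$$
The sets in the last sum are almost surely disjoint, because two of the cells $\sigma^*$ can meet only in the dual cell of a $(j+1)$-simplex. The $1$-chain $T\cap\tau^*$ has compact support, so its boundary has an even number of points. This says that $\tau$ has the same coefficient in $P\partial T$ and in $\partial PT$.
\end{proof}

\begin{proposition}\label{prop:folner}
If $\LI{k-1}$ fails, then $M$ carries a minimizing $k$-measure.
\end{proposition}

\begin{proof}
There are nonzero finite simplicial boundaries $z_i$ of dimension $k-1$ such that every finite simplicial filling of $z_i$ has at least $i|z_i|$ simplices. By (F1), there is a chain $T_i$ of least mass among all $k$-chains with boundary $z_i$. Almost surely $PT_i$ is a finite filling of $z_i$, so
$$i|z_i|\le\E|PT_i|\le C_0\Mass(T_i).$$
Define
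$$\nu_i:=\frac1{\Mass(T_i)}\sum_{\gamma\in\Gamma}\delta_{\gamma T_i}.$$
These measures are invariant and have intensity one, and all the deficits vanish. Furthermore,
$$\nu_i\{\spt\partial T\cap B_R\ne\emptyset\}\le C(R)\frac{|z_i|}{\Mass(T_i)}\to0.$$
The result follows from Proposition \ref{prop:limit} and Remark \ref{rem:c}.
\end{proof}

\subsection{Filling sparse cycles}

We will fill cycles by cutting them into finite pieces. Let $z$ be a simplicial $j$-cycle with $j\ge1$, let $A=\{x(\sigma):\sigma\in z\}$, and let $a:A\to\Gamma$ be any map. Put
$$z_\gamma:=\{\sigma\in z:a(x(\sigma))=\gamma\}.$$
Call two $j$-simplices {\it adjacent} if they share a $(j-1)$-face. Since $z$ is a cycle, every face in $\partial z_\gamma$ lies in a simplex of $z_\gamma$ and in a simplex of $z\setminus z_\gamma$. Hence
\begin{equation}\label{eq:cut}
|\partial z_\gamma|\le\#\{(\sigma,\sigma')\hbox{ adjacent}:\sigma\in z_\gamma,\ \sigma'\in z\setminus z_\gamma\}.
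\end{equation}

We first apply this to finite cycles. The cutting is then an instance of metric sparsification \cite{CTWY}, which also appears in connection with linear filling inequalities for cocompact Hadamard spaces in \cite{Had}. For hyperbolic groups and integer coefficients, the higher linear inequalities are due to Lang \cite{Lan}.

\begin{proposition}\label{prop:exact}
Suppose that $\Gamma$ is exact, $1\le j\le n-1$ and $H_j(X;\Z_2)=0$. Then $\LI{j-1}$ implies $\LI j$.
\end{proposition}

\begin{proof}
Let $C$ be the constant in $\LI{j-1}$. Let $F$ be the finite set of elements $x(\sigma)^{-1}x(\sigma')$ with $\sigma,\sigma'$ adjacent. Take $F'$ and $m_x$ from the definition of exactness, with $\varepsilon=1/(2CN)$.

Given a finite $j$-cycle $z$, cut it by the random map $a(x)=a_{m_x}$. By \eqref{eq:clocks} and \eqref{eq:cut}, there is a realization for which
$$\sum_\gamma|\partial z_\gamma|\le N\varepsilon|z|.$$
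Choose $y_\gamma$ with $\partial y_\gamma=\partial z_\gamma$ and $|y_\gamma|\le C|\partial z_\gamma|$. Then choose a finite chain $c_\gamma$ with $\partial c_\gamma=z_\gamma+y_\gamma$. We make these choices so that $\gamma^{-1}y_\gamma$ and $\gamma^{-1}c_\gamma$ depend only on $\gamma^{-1}z_\gamma$, and vanish when it does. Since $a(x)\in xF'$, there are only finitely many possibilities for $\gamma^{-1}z_\gamma$. Hence $|c_\gamma|\le C'|z_\gamma|$, with $C'$ independent of $z$.

The chain $c=\sum c_\gamma$ satisfies $|c|\le C'|z|$, and the cycle $z+\partial c=\sum y_\gamma$ has at most $|z|/2$ simplices. Repeating this step, we fill $z$ with at most $2C'|z|$ simplices.
\end{proof}

We now turn to random cycles. Fr\k{a}czyk \cite{Fr} proved that sparse factor subsets of an exact group can be cut cheaply into pieces of bounded size. His idea is to record, at each point of the set, how much information each label contributes to the presence of that point. We need a cut which is itself a factor, but we do not need a bound on the size of the pieces. We prove this version by carrying out his idea with the F\"ollmer drift (\cite{Fo}, \cite{Le}).

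\begin{lemma}\label{lem:anchor}
Let $A\subset\Gamma$ be a factor with $\Prob(e\in A)=\delta\in(0,1/3]$. Then there is a factor map $a:A\to\Gamma$ such that
$$\Prob\big(x,y\in A,\ a(x)\ne a(y)\big)\le\frac{24\,\delta}{\sqrt{\log(1/\delta)}}\quad\hbox{for all }x,y\in\Gamma.$$
\end{lemma}

\begin{proof}
All standard atomless probability spaces are isomorphic, so we may assume that the labels are independent Brownian motions $B=(B^\gamma)_{\gamma\in\Gamma}$ on $[0,1]$. Let $(\mathcal F_t)$ be their filtration. In this proof $\|\cdot\|$ denotes the norm of $L^2([0,1];\ell^2(\Gamma))$.

{\it Step 1.} Let $U$ be an event with $0<\Prob(U)<1$. Put $\ell_U=-\log\Prob(U)$, and write $\Prob_U$, $\E_U$ for conditioning on $U$. By the martingale representation theorem,
$$Z_t:=\Prob(U\,|\,\mathcal F_t)=\Prob(U)+\int_0^tm\cdot dB$$
for a unique square-integrable predictable process $m$. Almost surely on $U$, the path $Z$ is positive and $Z_1=1$. Put $v_U=m/Z$ where $Z>0$, and $v_U=0$ elsewhere. By Girsanov's theorem for an absolutely continuous change of measure, $W_U=B-\int v_U\,dt$ is a family of independent Brownian motions under $\Prob_U$. By It\^o's formula, $\Prob_U$-almost surely
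\begin{equation}\label{eq:ito}
\log\frac{Z_t}{Z_0}=\int_0^tv_U\cdot dB-\frac12\int_0^t|v_U|^2\,ds=\int_0^tv_U\cdot dW_U+\frac12\int_0^t|v_U|^2\,ds.
\end{equation}
The left side is at most $\ell_U$, with equality at $t=1$. Stopping when $\int|v_U|^2$ reaches a given level and taking expectations, we see that $\E_U\|v_U\|^2\le2\ell_U$. Hence $J=\int_0^1v_U\cdot dW_U$ has mean zero and variance at most $2\ell_U$, and $\ell_U=J+\frac12\|v_U\|^2$. It follows that $v_U\ne0$ almost surely on $U$. By Chebyshev's inequality,
\begin{equation}\label{eq:large}
\Prob_U\big(\|v_U\|^2<\ell_U\big)=\Prob_U(J>\ell_U/2)\le8/\ell_U.
\end{equation}

{\it Step 2.} Let $V\subset U$ have positive probability. Under $\Prob_V$, the first equality in \eqref{eq:ito} holds for both $U$ and $V$. Subtracting them at $t=1$ and substituting $dB=dW_V+v_V\,dt$, we get
$$\ell_V-\ell_U=\int_0^1(v_V-v_U)\cdot dW_V+\frac12\|v_V-v_U\|^2.$$
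Both drifts are square-integrable under $\Prob_V$, so the stochastic integral has mean zero. Since $2s\log(1/s)\le1$ on $(0,1]$, we obtain
\begin{equation}\label{eq:close}
\E\big[\|v_V-v_U\|^2\,1_V\big]=2\,\Prob(V)\log\frac{\Prob(U)}{\Prob(V)}\le\Prob(U).
\end{equation}

{\it Step 3.} Let $v_x$ be the drift of the event $\{x\in A\}$, and put $\ell=\log(1/\delta)>1$. For $x\in A$ define a probability vector on $\Gamma$ by
$$p_x(\gamma):=\frac1{\|v_x\|^2}\int_0^1|v_x^\gamma|^2\,dt.$$
By uniqueness in the martingale representation, the family $(p_x)_{x\in A}$ is a factor. Let $V=\{x,y\in A\}$, which we may assume to have positive probability. By the Cauchy--Schwarz inequality, on $V$ we have
$$\|p_x-p_y\|_1\le2\,\Big\|\frac{v_x}{\|v_x\|}-\frac{v_y}{\|v_y\|}\Big\|\le\frac{4\|v_x-v_y\|}{\|v_x\|}.$$
Comparing both $v_x$ and $v_y$ with $v_V$ by means of \eqref{eq:close}, we find $\E[\|v_x-v_y\|1_V]\le2\delta$. We use the trivial bound $\|p_x-p_y\|_1\le2$ where $\|v_x\|^2<\ell$. Then \eqref{eq:large} gives
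$$\E\big[\|p_x-p_y\|_1\,1_V\big]\le\frac{16\delta}{\ell}+\frac{8\delta}{\sqrt\ell}\le\frac{24\delta}{\sqrt\ell}.$$
Finally, put $a(x)=a_{p_x}$, with fresh exponential clocks, and apply \eqref{eq:clocks}.
\end{proof}

\begin{proposition}\label{prop:fill}
Suppose that $1\le j\le n-1$, that $H_j(X;\Z_2)=0$, and that $\LI{j-1}$ and $\LI j$ hold. Then there are $\delta_0\in(0,1/3]$ and $C_1\ge1$ such that every cycle $z\in\mathcal C_j$ with $\rho(z)\le\delta_0$ is the boundary of some $c\in\mathcal C_{j+1}$ with $\rho(c)\le C_1\rho(z)$.
\end{proposition}

\begin{proof}
Let $C\ge1$ be a constant for both isoperimetric inequalities. Choose $\delta_0$ so small that $\varepsilon:=24/\sqrt{\log(1/\delta_0)}$ satisfies $CN^2\varepsilon\le1/2$.

Let $0<\rho(z)\le\delta_0$. The set $A=\{x(\sigma):\sigma\in z\}$ satisfies $\Prob(e\in A)\le\rho(z)$. Cut $z$ by the map of Lemma \ref{lem:anchor}. By mass transport $\E|z_e|=\rho(z)$, so all the pieces $z_\gamma$ are almost surely finite. By \eqref{eq:cut} and mass transport again,
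$$\E|\partial z_e|\le\sum_{x(\sigma)=e}\ \sum_{\sigma'\text{ adjacent to }\sigma}\Prob\big(\sigma,\sigma'\in z,\ a(x(\sigma))\ne a(x(\sigma'))\big)\le N^2\varepsilon\rho(z).$$
Choose finite chains $y_\gamma$ and $c_\gamma$ with
$$\partial y_\gamma=\partial z_\gamma,\quad|y_\gamma|\le C|\partial z_\gamma|,\qquad\partial c_\gamma=z_\gamma+y_\gamma,\quad|c_\gamma|\le C|z_\gamma+y_\gamma|,$$
in such a way that $\gamma^{-1}y_\gamma$ and $\gamma^{-1}c_\gamma$ depend only on $\gamma^{-1}z_\gamma$. There are countably many finite chains, so these families are factors. By \eqref{eq:mtp}, the sums $z^{(1)}=\sum y_\gamma$ and $c^{(0)}=\sum c_\gamma$ are well defined, and
$$z^{(1)}=z+\partial c^{(0)},\qquad\rho(z^{(1)})\le\tfrac12\rho(z),\qquad\rho(c^{(0)})\le2C\rho(z).$$

Repeating the construction, we get $z^{(i+1)}=z^{(i)}+\partial c^{(i)}$ with $\rho(z^{(i)})\le2^{-i}\rho(z)$ and $\rho(c^{(i)})\le2^{1-i}C\rho(z)$. By the Borel--Cantelli lemma, almost surely each simplex lies in finitely many of these chains. So $c=\sum_ic^{(i)}$ satisfies $\partial c=z$ and $\rho(c)\le4C\rho(z)$.
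\end{proof}

\subsection{A waist inequality for random cycles}

Put $q=n-k$. Give the simplices independent labels $u_\sigma$, uniform in $(0,1)$. For $t\in[0,1]$, define additive operators on simplicial chains by
$$r_tc:=\{\sigma\in c:u_\sigma\le t\},\qquad D_t:=\partial r_t+r_t\partial.$$
The operator $D_t$ lowers the dimension by one and commutes with $\partial$. Since $r_0=0$, $r_1$ is the identity and we work modulo two, we have $D_0=D_1=0$. For every factor chain $c$, even one which depends on the labels $u_\sigma$,
\begin{equation}\label{eq:thin}
\rho(r_tc+r_{t'}c)\le N|t-t'|,\qquad\rho(D_tc)\le2(n+1)\rho(c).
\end{equation}
Our sweepout of $X$ is
$$\varphi(t):=D_{t_q}\cdots D_{t_1}[X]\in\mathcal C_k,\qquad t\in[0,1]^q.$$
Each $\varphi(t)$ is a cycle, and $\varphi$ vanishes on the boundary of the cube. By \eqref{eq:thin}, it is Lipschitz with respect to $\rho$.

\begin{definition}
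We say that the {\it waist inequality} $\WI k$ holds if there is $\theta>0$ such that
$$\max_{t\in[0,1]^q}\rho\big(\varphi(t)+\partial h(t)\big)>\theta$$
for every continuous map $h:[0,1]^q\to\mathcal C_{k+1}$ which vanishes on the boundary of the cube. The map $h$ may depend on the labels $u_\sigma$ and on any further labels.
\end{definition}

\begin{proposition}\label{prop:waist}
If $M$ is aspherical and $\LI j$ holds for all $k-1\le j\le n-1$, then $\WI k$ holds.
\end{proposition}

\begin{proof}
Let $\delta_0$ and $C_1$ be constants for Proposition \ref{prop:fill} in all the dimensions $k\le j\le n-1$. Put $\kappa=2(q+1)C_1$ and $\theta=\delta_0\kappa^{-q-1}$. Suppose that $h$ is as in the definition and that $\rho(\varphi(t)+\partial h(t))\le\theta$ for all $t$.

Divide the box $Q=[0,1]^q\times[0,1+\frac1m]$ into cubes of side $1/m$. At the vertices of this grid, define
$$\Psi(t,s):=\varphi(t)+\partial r_sh(t)\quad\hbox{if }s\le1,\qquad\Psi\big(t,1+\tfrac1m\big):=0.$$
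The first expression is uniformly continuous on $[0,1]^{q+1}$, and it has density at most $\theta$ when $s=1$. So, for large $m$, the values of $\Psi$ at the two ends of any edge are at distance at most $\theta$.

We will extend $\Psi$ to the cubes $\tau$ of dimension $1\le i\le q$, and then additively to sums of cubes, so that
\begin{equation}\label{eq:chainmap}
\Psi(\tau)\in\mathcal C_{k+i},\qquad\partial\Psi(\tau)=\Psi(\partial\tau),\qquad\rho(\Psi(\tau))\le\kappa^i\theta.
\end{equation}

On the top and side faces of $Q$ the values at all vertices are zero. We put $\Psi(\tau)=0$ for every cube in these faces.

A cube in the bottom face has the form $\tau=\tau_1\times\dots\times\tau_q$, where each $\tau_l$ is a point or an interval. Put $D(\{t\})=D_t$ and $D([t,t'])=r_t+r_{t'}$, and define
$$\Psi(\tau):=D(\tau_q)\cdots D(\tau_1)[X].$$
This agrees with $\varphi$ at the vertices, and it vanishes if $\tau$ also lies in a side face. For points and for intervals we have $\partial D(\tau_l)+D(\tau_l)\partial=D(\partial\tau_l)$. Since $\partial[X]=0$, it follows that $\partial\Psi(\tau)=\Psi(\partial\tau)$. If $\tau$ has positive dimension, then \eqref{eq:thin} gives $\rho(\Psi(\tau))\le C/m$, which is at most $\theta$ for large $m$.

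On the remaining cubes we proceed by induction on $i$. The chain $\Psi(\partial\tau)$ is a cycle of dimension $k+i-1\le n-1$. Its density is at most $\theta$ if $i=1$, and at most $2i\kappa^{i-1}\theta$ if $i\ge2$. In both cases this is at most $\delta_0$. We let $\Psi(\tau)$ be the filling given by Proposition \ref{prop:fill}, and \eqref{eq:chainmap} follows.

Now let $\tau$ be a cube of dimension $q+1$. Then $\Psi(\partial\tau)$ is an $n$-cycle of density at most $\kappa^{q+1}\theta<1$. It is equal to $0$ or to $[X]$, and the event that it equals $[X]$ is invariant, so this event has probability $0$ or $1$. Since $\rho([X])\ge1$, we conclude that $\Psi(\partial\tau)=0$. Summing over all such cubes gives $\Psi(\partial Q)=0$.

On the other hand, only the bottom face contributes to $\Psi(\partial Q)$, and the sum over its $q$-cubes telescopes:
$$\Psi(\partial Q)=(r_0+r_1)^q[X]=[X].$$
This is a contradiction.
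\end{proof}

In codimension one, the Poincar\'e inequality \eqref{eq:gap} is enough.

\begin{proposition}\label{prop:waist1}
If $\Gamma$ is nonamenable, then $\WI{n-1}$ holds.
\end{proposition}

\begin{proof}
Here $q=1$ and $\varphi(t)=\partial r_t[X]$. The $n$-chains $c(t)=r_t[X]+h(t)$ depend continuously on $t$, with $c(0)=0$, $c(1)=[X]$ and $\partial c(t)=\varphi(t)+\partial h(t)$. Fix an $n$-simplex $\sigma$ and choose $t$ with $\Prob(\sigma\in c(t))=1/2$. Let $f_\gamma$ be the indicator of the event $\{\gamma\sigma\in c(t)\}$.

For each generator $s$, fix a path of adjacent $n$-simplices from $\sigma$ to $s\sigma$. If $f_s\ne f_e$, this path crosses a face of $\partial c(t)$. Hence \eqref{eq:gap} gives $\kappa_0/4\le C\rho(\partial c(t))$, where $C$ is the total length of the paths.
\end{proof}

\subsection{Local descent and existence of minimizing measures}\label{sec:descent}

We now decrease the area of the sweepout by random local replacements. The accounting of the expected gain is the one used for energy-lowering flips in zero-temperature spin dynamics \cite{NNS}.

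\begin{proposition}\label{prop:descent}
If $\WI k$ holds, then $M$ carries a minimizing $k$-measure which is a probability measure.
\end{proposition}

\begin{proof}
Suppose that it does not. Let $\theta$ be the constant in $\WI k$ and put $\theta'=\theta/C_0$. Let $\Lambda\ge\theta'$ be an upper bound for the area of the $k$-skeleton of $M$, so that $I(\varphi(t))\le\Lambda$ for all $t$. There are $R$ and $\eta>0$ such that every random $k$-cycle $T$ with invariant law satisfies
\begin{equation}\label{eq:deficit}
\theta'\le I(T)\le\Lambda\quad\Longrightarrow\quad\E\,\Delta_R(T)\ge\eta.
\end{equation}
Otherwise we could take a counterexample for each $R=i$, $\eta=1/i$, and apply Proposition \ref{prop:limit} to their laws.

For each chain $Z$ of the form $T\cap B_R$, choose a normal $(k+1)$-chain $S(Z)$ with compact support in $B_R$ such that
$$\Mass(Z)-\Mass(Z+\partial S(Z))\ge\tfrac12\Delta_R(Z),\qquad S(0)=0.$$
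Let $F=\{\gamma:\gamma B_R\cap B_R\ne\emptyset\}$. This is a finite symmetric set containing $e$. One {\it round} of the descent is defined as follows. Give the elements of $\Gamma$ fresh uniform labels, and call $\gamma$ {\it active} if its label is the largest one in $\gamma F$. Each element is active with probability $1/|F|$, and the balls $\gamma B_R$ with $\gamma$ active are disjoint. We replace $T$ by
$$T'=T+\partial\sum_{\gamma\text{ active}}\gamma S\big(\gamma^{-1}T\cap B_R\big).$$
By mass transport, $I(T)-I(T')$ is the expected gain of the replacement made at $e$. The fresh labels are independent of $T$, so
\begin{equation}\label{eq:gain}
I(T')\le I(T)-\frac1{2|F|}\,\E\,\Delta_R(T).
\end{equation}

Start from $T_0(t)=\varphi(t)$ and perform $l>2|F|\Lambda/\eta$ rounds, using the same fresh labels for all $t$. We obtain cycles
$$T_i(t)=\varphi(t)+\partial H_i(t),\qquad0\le i\le l,$$
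where $H_i(t)$ is the sum of the chains used in the first $i$ rounds. By induction, the parts of $T_i(t)$ and $H_i(t)$ in a given ball are determined by the simplicial chain $\varphi(t)$ and the sets of active elements in a larger ball, whose radius does not depend on $t$. These data take only finitely many values. In particular, all the chains are measurable, and they are factors. By \eqref{eq:deficit} and \eqref{eq:gain}, the intensity never increases, and it drops by at least $\eta/(2|F|)$ in each round as long as it is at least $\theta'$. Therefore
$$I(T_l(t))\le\theta'\quad\hbox{for all }t\in[0,1]^q.$$

Take $P$ from Lemma \ref{lem:P}, again with the same fresh labels for all $t$, and put $h(t)=PH_l(t)\in\mathcal C_{k+1}$. Then
$$\rho\big(\varphi(t)+\partial h(t)\big)=\rho\big(PT_l(t)\big)\le C_0\theta'=\theta\quad\hbox{for all }t.$$
On the boundary of the cube $\varphi(t)=0$, so nothing is replaced and $h(t)=0$. Finally, a simplex has the same coefficient in $h(t)$ and $h(t')$ unless $\varphi(t)$ and $\varphi(t')$ differ within a fixed distance of it. Hence
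$$\rho(h(t)+h(t'))\le C\rho(\varphi(t)+\varphi(t')),$$
and $h$ is continuous. This contradicts $\WI k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\LI{k-1}$ fails, apply Proposition \ref{prop:folner}. Suppose that it holds. Since $X$ is contractible and $\Gamma$ is exact, Proposition \ref{prop:exact} gives $\LI j$ for all $k-1\le j\le n-1$. By Propositions \ref{prop:waist} and \ref{prop:descent}, there is a minimizing $k$-measure which is a probability measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
The group $\Gamma$ is exact and $\LI1$ holds. By Proposition \ref{prop:exact}, $\LI j$ holds for all $1\le j\le n-1$. Since $k\ge2$, Propositions \ref{prop:waist} and \ref{prop:descent} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim1}]
If $\Gamma$ is nonamenable, Propositions \ref{prop:waist1} and \ref{prop:descent} give a minimizing probability measure. From now on let $\Gamma$ be amenable. Then it has one or two ends.

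If $\Gamma$ has one end, then $H_{n-1}(X;\Z_2)\cong H^1_c(X;\Z_2)=0$. The group is exact and $\LI{n-1}$ fails, so $\LI{n-2}$ fails by Proposition \ref{prop:exact}. Proposition \ref{prop:folner} gives a minimizing measure.

If $\Gamma$ has two ends, it has an infinite cyclic subgroup $\langle g\rangle$ of finite index. The closed manifold $M_i=X/\langle g^i\rangle$ has $H_{n-1}(M_i;\Z_2)\cong H^1(M_i;\Z_2)\ne0$. Let $\Sigma_i$ be a cycle of least mass in the nonzero class, and let $T_i$ be its preimage in $X$. The measures
$$\nu_i:=\frac1{\Mass(\Sigma_i)}\sum_{\gamma\in\Gamma/\langle g^i\rangle}\delta_{\gamma T_i}$$
are invariant and have intensity one. For fixed $R$ and large $i$, every ball of radius $R$ in $X$ embeds in $M_i$, so $\Delta_R(\gamma T_i)=0$ for all $\gamma$. Proposition \ref{prop:limit} and Remark \ref{rem:c} give a minimizing measure.

It remains to show that no minimizing $(n-1)$-measure $\nu$ is a probability measure. Since $X$ is simply connected, every $(n-1)$-cycle $T$ is the boundary of a set $E$ of locally finite perimeter. Let $G$ be a finite union of closed $n$-simplices. If $T$ is area-minimizing, comparison with $T+\partial(E\cap G)$ gives
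$$\|T\|({\rm int}\,G)\le\mathcal H^{n-1}(\partial G).$$
If $\nu$ were a probability measure, integration would give
$$I(\nu)\,\#\{\gamma:\gamma\Omega\subset{\rm int}\,G\}\le\mathcal H^{n-1}(\partial G).$$
Letting $G$ run through a F\o lner sequence, we would get $I(\nu)=0$, a contradiction.
\end{proof}

\subsection{Examples}

Theorem \ref{thm:hyp} applies to symmetric spaces even in dimensions in which they have no totally geodesic submanifolds.

\begin{example}
Let $X$ be a rank one symmetric space of noncompact type, with isometry group $G$, and let $2\le k<\dim X$. Choose a torsion-free cocompact lattice $\Gamma\subset G$, and let $\nu$ be the probability measure given by Theorem \ref{thm:hyp}. Then
$$\int_{G/\Gamma}g_*\nu\,d(g\Gamma),$$
taken with respect to the invariant probability measure on $G/\Gamma$, is the law of a nonzero random area-minimizing $k$-cycle which is invariant under all isometries of $X$. This includes real hypersurfaces in complex hyperbolic spaces, and the dimensions $9\le k\le15$ in the octonionic hyperbolic plane.
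\end{example}

Outside codimension one, asphericity cannot simply be dropped from Theorem \ref{thm:main}.

\begin{example}
Let $M=S^3\times(\R/\Z)$ with the product metric, and let $T$ be an area-minimizing $2$-cycle in $X=S^3\times\R$. Fix an integer $L\ge2$. By (F2), we can slice $T$ at a level in $(0,1)$ and at a level in $(L,L+1)$ so that the length of each slice is at most the area of $T$ in the corresponding slab. Each slice bounds, in its copy of $S^3$, a chain whose area is at most a constant times its length. Since $H_2(X;\Z_2)=0$, we may replace the part of $T$ between the slices by these two fillings. This gives
$$\|T\|\big(S^3\times[1,L)\big)\le C\|T\|\big(S^3\times[0,1)\big)+C\|T\|\big(S^3\times[L,L+1)\big).$$
A minimizing $2$-measure $\nu$ would therefore satisfy $(L-1)I(\nu)\le2CI(\nu)$ for every $L$, which is impossible.
\end{example}

Exactness enters the proof of Theorem \ref{thm:main} only through Proposition \ref{prop:exact}. So a closed aspherical manifold without a minimizing $k$-measure would have to satisfy $\LI{k-1}$ and violate $\LI j$ for some $j\ge k$. We do not know whether such a manifold exists. We also leave open the case of integer coefficients, and our construction gives no control of the topology of the cycles.

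\end{document}
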